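# The Breuil–Mézard conjecture and modularity lifting in all regular weights, in dimensions two and three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Breuil–Mézard conjecture for $\mathrm{GL}_2(K)$, for every finite extension $K/\mathbb Q_p$ with $p$ odd, in all regular weights and for all inertial types. We also prove the corresponding modularity lifting theorem over any totally real field. The new input is local and holds in every dimension: each irreducible component of the trianguline variety is finite over a Fredholm hypersurface with integral coefficients. This reduces automorphy lifting in all regular weights to potential diagonalizability in the minimal regular weight. A theorem of Bartlett, Le Hung and Levin then gives the same results in dimension three for $p\ge5$.

## 1. Introduction

Gee's theorem on companion forms [Gee] was an early step towards determining the weights in which a mod $p$ representation over a totally real field is modular. That problem is now solved under the Taylor–Wiles hypothesis [GK, GLS]. The Fontaine–Mazur conjecture predicts much more: *every* geometric lift, in every regular weight, is modular. The local counterpart is the Breuil–Mézard conjecture [BM]. We prove both statements.

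**Theorem A.** *Let $p$ be odd and $F$ totally real. Let $\rho:G_F\to\mathrm{GL}_2(\overline{\mathbb Q}_p)$ be continuous and unramified almost everywhere. Suppose that:*

1. *$\rho$ is de Rham above $p$, with distinct Hodge–Tate weights at every embedding;*
2. *$\bar\rho$ is modular;*
3. *$\bar\rho(G_{F(\zeta_p)})$ is adequate.*

*Then, up to twist, $\rho$ comes from a Hilbert modular eigenform.*

Adequacy is meant in the sense of [Tho]. For $p\ge7$, condition 3 just says that $\bar\rho|_{G_{F(\zeta_p)}}$ is irreducible. There is no condition on the splitting of $p$, on the size of the weights, or on $\bar\rho$ at $p$.

Let $K/\mathbb Q_p$ be finite, and let $\bar r$ be an $n$-dimensional mod $p$ representation of $G_K$. For a regular Hodge type $\lambda$ and an inertial type $\tau$, let $R^{\mathrm{crys},\lambda,\tau}$ and $R^{\mathrm{ss},\lambda,\tau}$ be the potentially crystalline and potentially semistable lifting rings of [Kis1]. Let $\sigma^{\mathrm{crys}}(\lambda,\tau)$ and $\sigma^{\mathrm{ss}}(\lambda,\tau)$ be the associated locally algebraic representations of $\mathrm{GL}_n(\mathcal O_K)$ [EG2, §8.2]. Write $e$ for Hilbert–Samuel multiplicity.

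**Theorem B.** *Let $n=2$ and $p\ge3$, or $n=3$ and $p\ge5$. There are unique integers $\mu_\sigma(\bar r)\ge0$, indexed by the Serre weights $\sigma$, such that*
$$e(R^{*,\lambda,\tau}/\varpi)=\sum_\sigma\big[\overline{\sigma^{*}(\lambda,\tau)}:\sigma\big]\,\mu_\sigma(\bar r)$$
*for all $\lambda$, all $\tau$, and $*\in\{\mathrm{crys},\mathrm{ss}\}$.*

Both theorems come from a reduction valid in all dimensions. The cyclotomic character $\chi$ has Hodge–Tate weight $1$. *Weight zero* means Hodge–Tate weights $0,-1,\dots,1-n$ at every embedding. Consider the statement:

**(PD$_n$)** For every finite $K/\mathbb Q_p$, every $n$-dimensional potentially crystalline representation of $G_K$ of weight zero is potentially diagonalizable in the sense of [BLGGT].

This holds for $n=2$, $p\ge3$ by Gee–Kisin [GK, Lemma 4.4.1]. It holds for $n=3$, $p\ge5$ by the preprint [BLL, Theorem 1.1], which we use only for $n=3$.

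**Theorem C.** *Let $p$ be odd and assume (PD$_n$). Let $F$ be an imaginary CM field with $\zeta_p\notin F$. Let $\rho:G_F\to\mathrm{GL}_n(\overline{\mathbb Q}_p)$ be continuous, unramified almost everywhere, and de Rham with regular weights above $p$, with $\rho^c\cong\rho^\vee\chi^{1-n}$. Suppose that $\bar\rho(G_{F(\zeta_p)})$ is adequate and that $\bar\rho$ comes from a regular algebraic, conjugate self-dual, cuspidal automorphic representation. Then so does $\rho$.*

Under (PD$_n$) we also prove the modularity conjecture of Breuil–Hellmann–Schraen [BHS1, Conjecture 3.23] (Theorem 5.1). For $n\ge4$ these results remain conditional. We do not treat $p=2$ or residual modularity.

**Previous results.**

- For $n=2$ and $K=\mathbb Q_p$, Theorem B is due to Kisin [Kis3], Paškūnas [Pas], Hu–Tan [HT] and Tung [Tun]. This gives Theorem A when $p$ splits completely. These proofs use the $p$-adic Langlands correspondence for $\mathrm{GL}_2(\mathbb Q_p)$.
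- For general $K$, the potentially crystalline case of weight zero is known for $n=2$ [Kis2, GK] and $n=3$ [BLL].
- Automorphy lifting is known for potentially diagonalizable representations [BLGGT].
- Further cases of the Breuil–Mézard conjecture concern generic tame types [LLHLM] or small crystalline weights [PY].
- Jiang [Jia] proves classicality in parallel weight and deduces cases of Theorem A with $p$ inert and $\bar\rho$ semisimple and generic at $p$. Matsumoto [Mat] treats some cases over $\mathbb Q_{p^2}$. Dieulefait [Die] treats potentially modular representations of multiplicity-free weight with $p$ unramified.

**Method.** Trianguline representations with bounded parameters have bounded height modulo a fixed small power of $p$ (§2). They therefore stay close to the reduced Emerton–Gee stack. That stack has exactly the dimension needed to make the trianguline variety finite over a Fredholm hypersurface (§3). Integrality of the Fredholm series shows that the infimum of the slope on each component is approached in weight zero. A weight zero point is either potentially crystalline or has a companion point of smaller slope (§4). A non-automorphic component of nearly minimal slope therefore cannot exist (§5).

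The estimate in §2 is in the spirit of the Tate–Sen method of [CC]. Fredholm hypersurfaces come from [CM], and the link between trianguline components and automorphy lifting comes from [BHS1]. The boundary of weight space has been used to propagate automorphy in [NT, Bel].

**Notation.** Throughout, $p$ is odd, $n\ge2$, and $\mathrm{val}(p)=1$. The coefficient field $E$ is a sufficiently large finite extension of $\mathbb Q_p$, with integers $\mathcal O$, uniformizer $\varpi$ and residue field $\mathbb F$. The open unit disc is $\mathbb B$. The character spaces of $K^\times$ and $\mathcal O_K^\times$ are $\mathcal T$ and $\mathcal W$. The algebraic character $z^k=\prod_{\tau:K\to E}\tau(z)^{k_\tau}$ has weight $k$.

## 2. A uniform bound for $(\varphi,\Gamma)$-modules

### 2.1. Lattices modulo $p$

Put $H_K=G_{K(\mu_{p^\infty})}$, $\Gamma_K=G_K/H_K$, $\mathbf E=\mathbb F_p((T))$ and $\mathbf E_K=(\mathbf E^{\rm sep})^{H_K}$. For a finite $\mathbb F_p[G_K]$-module $W$, put
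$$M(W)=(W\otimes\mathbf E^{\rm sep})^{H_K},\qquad M^+(W)=(W\otimes\mathcal O_{\mathbf E^{\rm sep}})^{H_K}.$$
Then $M^+$ is the lattice of elements of $M$ with bounded $\varphi$-orbit. It is left exact in $W$. For an $\mathcal O_{\mathbf E_K}$-lattice $\mathfrak M\subset M$, write $\varphi^*\mathfrak M$ for the span of $\varphi(\mathfrak M)$.

**Lemma 2.1.** *If $h\ge0$ and $T^h\mathfrak M\subset\varphi^*\mathfrak M$, then $T^{h+1}M^+\subset\mathfrak M$.*

*Proof.* Let $a\ge0$ be minimal with $T^aM^+\subset\mathfrak M$, and put $b=\lceil(a+h)/p\rceil$. For $x\in M^+$ we have $\varphi(T^bx)\in T^{a+h}M^+\subset\varphi^*\mathfrak M$. Since $\varphi$ sends a basis of $\mathfrak M$ to a basis of $\varphi^*\mathfrak M$, we get $T^bx\in\mathfrak M$. So $a\le b$, which gives $a\le h+1$. ∎

Let $1\ne\gamma\in\Gamma_K$ with $\chi(\gamma)\equiv1\pmod p$, so that $\gamma(T)/T\equiv1\pmod T$. Call $W$ *$(h,\gamma)$-bounded* if $M(W)$ has a lattice $\mathfrak M$ with
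$$T^h\mathfrak M\subset\varphi^*\mathfrak M\subset\mathfrak M,\qquad(\gamma-1)\mathfrak M\subset T\mathfrak M.\tag{2.1}$$
Such a lattice satisfies
$$T^{h+1}M^+\subset\mathfrak M\subset M^+,\qquad(\gamma^{p^i}-1)\mathfrak M=(\gamma-1)^{p^i}\mathfrak M\subset T^{p^i}\mathfrak M.\tag{2.2}$$

For fixed $(h,\gamma)$, boundedness is preserved by finite direct sums, quotients and submodules. For a quotient, take the image of $\mathfrak M$. For a submodule $M'$, take $\mathfrak M'=\mathfrak M\cap M'$. A basis of $\mathfrak M'$ extends to one of $\mathfrak M$, so $\varphi^*\mathfrak M'=\varphi^*\mathfrak M\cap M'$.

### 2.2. The bound

In this subsection the base field is $\mathbb Q_p$, and $\Gamma=\mathbb Z_p^\times$.

**Theorem 2.2.** *Let $\mathcal D$ be a family of $(\varphi,\Gamma)$-modules over the Robba ring of an affinoid space $\Omega$, and fix $n$. There are $\varepsilon\in(0,1]$, $h$ and $\gamma$ with the following property.*

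*Let $L/\mathbb Q_p$ be any finite extension. Let $V$ be an $L$-representation of $G_{\mathbb Q_p}$ such that $D=D_{\rm rig}(V)$ is a successive extension of $n$ fibres of $\mathcal D$ at $L$-points. Let $\Lambda\subset V$ be any stable lattice, and put $\mathfrak b_L=\{a\in\mathcal O_L:\mathrm{val}(a)\ge\varepsilon\}$. Then $M^+(\Lambda/\mathfrak b_L\Lambda)$ satisfies (2.1).*

*Proof.* For rational $0<s\le1$, let $\mathcal R^s$ be the ring of functions over $L$ on $0<\mathrm{val}(T)\le s$, and let $\mathcal R=\bigcup_s\mathcal R^s$. Let $|\cdot|_s$ be the Gauss norm with $|T|_s=p^{-s}$, and let $\mathcal E_s$ be the completed fraction field. It is discretely valued. The map $\varphi:\mathcal E_s\to\mathcal E_{s/p}$ and the action of $\Gamma$ are isometric.

A *model of radius $r$* of a $(\varphi,\Gamma)$-module $Q$ is a $\Gamma$-stable finite projective $\mathcal R^r$-form $Q^r$ such that $\varphi$ induces $\varphi^*Q^r\cong Q^{r/p}$. Here $Q^s=Q^r\otimes\mathcal R^s$ for $s\le r$. We then have
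$$Q^{s/p}=\bigoplus_{i=0}^{p-1}(1+T)^i\varphi(Q^s).\tag{2.3}$$
The same decomposition holds over the fields $\mathcal E_s$. The usual left inverse $\psi$ of $\varphi$ maps $Q^{s/p}$ to $Q^s$.

**Step 1: a uniform radius.** Let $\gamma_*$ topologically generate $\Gamma$. For any affinoid family, $\gamma_*-1$ is bijective on the $\psi=0$ part at every sufficiently small radius [KPX, Theorem 3.1.1]. Choose $r$ such that $\mathcal D$ has a model of radius $r$, and such that this bijectivity holds for $\mathrm{Hom}(\mathrm{pr}_1^*\mathcal D,\mathrm{pr}_2^*\mathcal D)$ over $\Omega\times\Omega$ at all radii $s\le r/p$.

We claim that $D$ has a model of radius $r$ which is a successive extension of fibres of $\mathcal D^r$. By induction, consider $0\to D'\to D\to D''\to0$, where $D'$ has such a model and $D''$ is a fibre. Put $Q=\mathrm{Hom}(D'',D')$. By dévissage, $\gamma_*-1$ is bijective on $(Q^s)^{\psi=0}$ for $s\le r/p$.

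Let $f\in\mathrm{Hom}(D'',D)$ be a linear section. Replacing $f$ by $\psi^kf$ for large $k$, we may assume $(\psi-1)f\in Q^r$. For $g\in\Gamma$, put $b_g=(g-1)f\in Q$. Then $(\psi-1)b_g\in Q^r$, and for large $k$
$$b_g=\psi^kb_g-\sum_{i<k}\psi^i(\psi-1)b_g\in Q^r.$$
The element $(\varphi\psi-1)f$ lies in $Q^{\psi=0}$. Its image under $\gamma_*-1$ is $(\varphi\psi-1)b_{\gamma_*}\in Q^{r/p}$, so it lies in $Q^{r/p}$. Hence
$$(\varphi-1)f=(\varphi\psi-1)f-\varphi(\psi-1)f\in Q^{r/p}.$$
So $D'^r\oplus f(D''^r)$ is the required model. Put $D_s=D^r\otimes\mathcal E_s$ for $s\le r$.

**Step 2: invariant norms.** Let $\mathcal R^{\rm int}\subset\mathcal R$ consist of the series with coefficients in $\mathcal O_L$. By [CC], $\Lambda$ defines a free étale $(\varphi,\Gamma)$-module $D^{\rm int}\subset D$ over $\mathcal R^{\rm int}$. It spans $D$, and $D^{\rm int}/\mathfrak b_L=M:=M(\Lambda/\mathfrak b_L\Lambda)$.

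Fix a basis of $D^{\rm int}$. For small $s$, let $|\cdot|_s$ also denote the maximum norm on $D_s$ in this basis. By convexity, every $f\in\mathcal R^{\rm int}$ satisfies $|f|_s\le p^{O(s)}$ as $s\to0$. Apply this to the matrices of $\varphi$ and of a given $g\in\Gamma$, and to their inverses. It follows that
$$\|x\|_s=\lim_{k\to\infty}|\varphi^kx|_{s/p^k}$$
defines a norm on $D_s$ for every $s\le r$, and that
$$\|\varphi x\|_{s/p}=\|x\|_s=\|gx\|_s,\qquad |x|_s\le p^{cs}\|x\|_s\quad\text{for small }s.\tag{2.4}$$
The constant $c$ depends on $\Lambda$, but it will not enter the final constants.

For $f\in\mathcal R^{\rm int}\cap\mathcal R^s$ we have $|f|_{s/p}\le\max(1,|f|_s)$. Therefore
$$\|x\|_{s/p}\le\max(1,\|x\|_s)\qquad(x\in D^{\rm int}\cap D^s).\tag{2.5}$$

**Step 3: a fixed element of $\Gamma$ acts close to the identity.** Let $\ell$ be $n$ times the maximal rank of $\mathcal D$. Choose generators $f_i$ of $\mathcal D$ over the circle $\mathrm{val}(T)=r$. By continuity, there is $\gamma_0$ with $\chi(\gamma_0)=1+p^{m_0}$ and $m_0\ge2$ such that each $(\gamma_0-1)f_i$ is a combination of the generators with coefficients of norm at most $|p|$.

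Choose $l$ with $p^l\ge4\ell$. Put $m=m_0+l$ and $\gamma_1=\gamma_0^{p^l}$. Fix $j$ with
$$\varepsilon:=r/p^j\le p^{-m}.$$
These choices depend only on $\mathcal D$ and $n$. Put
$$a=T^{p^{m_0}-1},\qquad\Delta=a^{-1}(\gamma_0-1),\qquad\eta=|T|_\varepsilon^{p^{m-1}}.$$

Since $|\gamma_0(T)/T-1|_\varepsilon=|a|_\varepsilon$, we have $|\Delta f|_\varepsilon\le|f|_\varepsilon$ on $\mathcal E_\varepsilon$. Also $\Delta(fx)=\gamma_0(f)\Delta x+\Delta(f)x$. So in each fibre of $\mathcal D$, the $\varphi^j(f_i)$ span a $\Delta$-stable lattice over the valuation ring $\mathcal O_\varepsilon$ of $\mathcal E_\varepsilon$. An extension of two modules with $\Delta$-stable lattices has one too: multiply the lattice in the submodule by a large negative power of $p$. Thus $D_\varepsilon$ has a $\Delta$-stable lattice.

Fix $x\in D_\varepsilon$, and put $B_i=\sum_{k<i}\mathcal O_\varepsilon\Delta^kx$ and $B=\bigcup_iB_i$. Then $B$ is free of rank at most $\ell$. Let $\mathfrak n$ be the maximal ideal of $\mathcal O_\varepsilon$. If $B_i$ and $B_{i+1}$ have the same image in $B/\mathfrak nB$, then $B_i+\mathfrak nB$ is $\Delta$-stable, so $B_i=B$ by Nakayama's lemma. Hence $B=B_\ell$.

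Since $\gamma_0$ is an isometry, $\|\Delta^ix\|_\varepsilon\le|a|_\varepsilon^{-i}\|x\|_\varepsilon$. By induction, $(\gamma_0-1)^kx\in a^kB$. We obtain the operator bound
$$\|(\gamma_0-1)^k\|_\varepsilon\le|a|_\varepsilon^{k-\ell}.$$
Now $\gamma_1-1\equiv(\gamma_0-1)^{p^l}$ modulo $p\mathbb Z[\gamma_0]$. Moreover $(p^{m_0}-1)(p^l-\ell)>p^{m-1}$ and $|p|<\eta$. Thus
$$\|\gamma_1-1\|_\varepsilon<\eta,\qquad\text{and hence}\qquad\|\gamma_1^{p^k}-1\|_\varepsilon\le\eta^{k+1}.\tag{2.6}$$

**Step 4: the decomposition (2.3) is uniformly bounded.** Let $x=\sum_k(1+T)^k\varphi(x_k)\in D_{\varepsilon/p}$ be nonzero. We claim that
$$\max_k\|x_k\|_\varepsilon\le\eta^{1-p}\|x\|_{\varepsilon/p}.\tag{2.7}$$

Write $\chi(\gamma_1)=1+up^m$ with $u$ a unit, and put $\theta=(1+T)^{up^{m-1}}$. Then
$$(\gamma_1-\varphi(\theta^b))\big((1+T)^k\varphi(y)\big)=(1+T)^k\varphi\big((\theta^k\gamma_1-\theta^b)y\big).$$
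For distinct $k,b\in\{0,\dots,p-1\}$ we have $|\theta^k-\theta^b|_\varepsilon=\eta$. By (2.6), $\theta^k\gamma_1-\theta^b$ multiplies norms by exactly $\eta$ if $k\ne b$, and has operator norm less than $\eta$ if $k=b$.

Choose $i$ with $\|x_i\|_\varepsilon$ maximal, and apply $\prod_{b\ne i}(\gamma_1-\varphi(\theta^b))$ to $x$, in any order. The $i$-th summand of the result has norm $\eta^{p-1}\|x_i\|_\varepsilon$. Every other summand has strictly smaller norm. The operator itself has norm at most $1$, by (2.4). This proves (2.7).

**Step 5: reduction.** Put
$$\mathfrak N=\{x\in D^{\rm int}\cap D^\varepsilon:\|x\|_\varepsilon\le1\},$$
and let $\mathfrak M$ be its image in $M$. It is an $\mathbb F_p[[T]]$-module. Put $C=(p-1)p^m$, so that $|T^C|_{\varepsilon/p}=\eta^{p-1}$.

*(a) $T\mathfrak M\subset M^+$.* Let $x\in\mathfrak N$, and let $\sum a_iT^i$ be a coordinate of $\varphi^kx$, with $k$ large. By (2.4), $\mathrm{val}(a_i)+i\varepsilon/p^k\ge-c\varepsilon/p^k$. If $a_i\notin\mathfrak b_L$, then $i>-p^k-c$. So $\varphi^k(T\bar x)=T^{p^k}\varphi^k(\bar x)$ stays bounded.

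*(b) $\mathfrak M$ spans $M$, and so is a lattice.* The span $M'$ of $\mathfrak M$ contains the image of $D^{\rm int}\cap D^\varepsilon$. Lift a basis of $M$ to $D^{\rm int}$. The lifts lie in $D^{\varepsilon/p^k}$ for some $k$. Iterating (2.3), which preserves $D^{\rm int}$, shows that $\varphi^k(M')$ spans $M$. Comparing dimensions gives $M'=M$.

*(c) $T^C\mathfrak M\subset\varphi^*\mathfrak M$.* For $x\in\mathfrak N$, (2.5) gives $\|T^Cx\|_{\varepsilon/p}\le\eta^{p-1}$. By (2.7), the components of $T^Cx$ lie in $\mathfrak N$.

*(d) $(\gamma-1)\mathfrak M\subset T^{C+3}\mathfrak M$, where $\gamma=\gamma_1^{p^{C+3}}$.* This follows from (2.6), because $T$ is a unit in $\mathcal R^{\rm int}$ and in $\mathcal R^\varepsilon$.

By (a), (c) and Lemma 2.1, $T^{C+1}M^+\subset\mathfrak M\subset T^{-1}M^+$. So (c) gives $T^{2C+p+1}M^+\subset\varphi^*M^+$. For $x\in M^+$, (d) gives $(\gamma-1)(T^{C+1}x)\in T^{C+2}M^+$, and hence $(\gamma-1)x\in TM^+$. Take $h=2C+p+1$. ∎

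## 3. The trianguline variety lies over a Fredholm hypersurface

Let $d=[K:\mathbb Q_p]$ and $\bar r:G_K\to\mathrm{GL}_n(\mathbb F)$. Let $R$ be the universal lifting ring of $\bar r$, with rigid generic fibre $\mathfrak X$.

A parameter $\delta\in\mathcal T^n$ is *regular* if, for $i\neq j$, the ratio $\delta_i/\delta_j$ is neither $z^{-k}$ nor $z^k\chi$ with all $k_\tau\ge0$. Let $U^{\rm reg}\subset\mathfrak X\times\mathcal T^n$ consist of the pairs $(r,\delta)$ with $\delta$ regular and $r$ trianguline of parameter $\delta$. Its Zariski closure is $X_{\rm tri}$. We use three known facts.

**(T1)** $U^{\rm reg}$ is Zariski open and dense in $X_{\rm tri}$, which is equidimensional of dimension $n^2+dn(n+1)/2$ [BHS1, Théorème 2.6].

**(T2)** If $(r,\delta)\in X_{\rm tri}$, the Sen weights of $r$ are the weights of the $\delta_i$. Moreover $r$ has a triangulation whose parameter $\delta'$ has every $\delta_i'/\delta_i$ algebraic [BHS1, Proposition 2.9; KPX, Theorem 6.3.13].

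**(T3)** Suppose that $\delta$ is locally algebraic, that its weights are distinct at each embedding, and that $\delta_i/\delta_j$ and $\chi\delta_i/\delta_j$ are non-algebraic for $i\ne j$. Then $X_{\rm tri}$ is normal at any of its points $(r,\delta)$ [BHS3, Corollary 3.7.10].

Let $\mathcal X_n$ be the Emerton–Gee stack of étale $(\varphi,\Gamma_K)$-modules. Its underlying reduced stack has dimension $dn(n-1)/2$, and $\operatorname{Spf}R\to\mathcal X_n$ is the versal map given by framing [EG2, Theorem 6.5.1, Proposition 3.6.3]. Let $I\subset R$ cut out the pullback of $\mathcal X_{n,\rm red}$. Since framing adds $n^2$ dimensions,
$$\dim R/I=q:=n^2+dn(n-1)/2,\qquad\dim X_{\rm tri}=q+\dim\mathcal W^n.\tag{3.1}$$

**Proposition 3.1.** *For every affinoid open $\Omega\subset\mathcal T$ there is $c>0$ such that $\mathrm{val}(f(r))\ge c$ for all $f\in I$ and all $(r,\delta)\in X_{\rm tri}$ with $\delta\in\Omega^n$.*

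*Proof.* A nonempty admissible open subset of $X_{\rm tri}$ meets $U^{\rm reg}$, so it suffices to treat points of $U^{\rm reg}$.

Apply Theorem 2.2 to the induction, from $K$ to $\mathbb Q_p$, of the universal rank one module over $\Omega$. Replace $\gamma$ by some $\gamma^{p^i}\in\Gamma_K$. For any $W$, the module $M^+(W)$ is a $(\varphi,\Gamma_K)$-equivariant direct summand of $M^+(\mathrm{Ind}\,W)$. So for every point under consideration, with coefficient field $L$, the representation $r\bmod\mathfrak b_L$ is $(h,\gamma)$-bounded.

Let $J$ be the intersection of the kernels of the corresponding maps $R\to\mathcal O_L/\mathfrak b_L$. It suffices to prove $I\subset\sqrt J$: if $I^N\subset J$, we can take $c=\varepsilon/N$. The punctured spectrum of $R/J$ is Jacobson, and $p\in J$. Normalizing one-dimensional quotients, we are reduced to showing that every local map $R/J\to A=k[[t]]$, with $k$ finite, kills $I$.

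Let $W_j$ be the resulting representation over $A/t^j$. By compactness, the kernel of $R\to A/t^j$ contains a finite intersection of the kernels defining $J$. So $W_j$ is a subquotient of a finite direct sum of representations $r\bmod\mathfrak b_L$. It is therefore $(h,\gamma)$-bounded.

Put $\mathfrak P=\varprojlim_j M^+(W_j)$. Left exactness gives exact sequences
$$0\to\mathfrak P\xrightarrow{t^j}\mathfrak P\to M^+(W_j).$$
For $i\ge j$, the image of $M^+(W_i)$ in $M(W_j)$ contains a lattice satisfying (2.1), and so contains $T^{h+1}M^+(W_j)$. By compactness, so does the image of $\mathfrak P$. Thus $\mathfrak P/t^j$ is a lattice in $M(W_j)$.

In particular $\mathfrak P/t$ is free of rank $n$ over $\mathcal O_{\mathbf E_K}\otimes k$. Since $\mathfrak P$ is $t$-adically complete and has no $t$-torsion, it is free of rank $n$ over $(\mathcal O_{\mathbf E_K}\otimes k)[[t]]$. This ring is the $T$-adic completion of $\mathcal O_{\mathbf E_K}\otimes A$.

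Passing to the limit in (2.1) and (2.2) gives
$$T^{2h+1}\mathfrak P\subset\varphi^*\mathfrak P\subset\mathfrak P,\qquad(\gamma^{p^i}-1)\mathfrak P\subset T^{p^i-h-1}\mathfrak P.$$
So $\mathfrak P[1/T]$ is étale, and its $\Gamma_K$-action is continuous for the $T$-adic topology, with $A$ *discrete*. It therefore defines a morphism $\operatorname{Spec}A\to\mathcal X_n$. (Finite Galois descent converts it to the $\mathbb Z_p$-tower used in [EG2].)

Since $A$ is reduced, this morphism factors through $\mathcal X_{n,\rm red}$. Its restriction to $A/t^j$ classifies $W_j$. So $I$ maps to zero in $A/t^j$ for every $j$. ∎

Fix a uniformizer $\pi$ of $K$. On $X_{\rm tri}$ define
$$u_i=(\delta_1\cdots\delta_i)(\pi),\qquad U=u_1\cdots u_n,\qquad\mathrm{sl}=\mathrm{val}(U).$$
We call $\mathrm{sl}$ the *slope*. Submodules of an étale $\varphi$-module have nonnegative degree. So $|u_i|\le1$ on $U^{\rm reg}$, and hence on $X_{\rm tri}$.

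Choose $y_1,\dots,y_q\in\mathfrak m_R$ lifting a system of parameters of $R/I$.

**Theorem 3.2.** *The map*
$$(y,\ \delta|_{\mathcal O_K^\times},\ U^{-1}):X_{\rm tri}\longrightarrow\mathbb B^q\times\mathcal W^n\times\mathbb A^1$$
*is finite. Each irreducible component of $X_{\rm tri}$ lies over a connected component $\mathcal S$ of $\mathbb B^q\times\mathcal W^n$, which is an open polydisc. Its image is the zero locus of an entire series*
$$P=1+\sum_{k\ge1}a_kY^k,$$
*where the $a_k$ are power series on $\mathcal S$ with coefficients in $\mathcal O$.*

*Proof.* Let $\mathcal U$ be an affinoid open in the target. On its preimage $|U|$ is bounded below, so each $|u_i|$ is bounded above and below. Hence $\delta$ lies in $\Omega^n$ for some affinoid $\Omega$.

A power of $\mathfrak m_R$ lies in $I+(y_1,\dots,y_q)$. By Proposition 3.1, the elements of $\mathfrak m_R$ are bounded on the preimage by a constant less than $1$.

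Use generators of $\mathfrak m_R$ and the $u_i$ to embed the preimage as a closed analytic subspace of $\mathcal U\times\mathbb B^N\times\mathbb G_m^n$. It lies in the product of $\mathcal U$, a smaller closed polydisc and a closed polyannulus. So it is both affinoid and proper over $\mathcal U$, and hence finite over $\mathcal U$.

By (3.1), the image $Z$ of a component is a hypersurface in $\mathcal S\times\mathbb A^1$. It is contained in $|Y|\ge1$.

Over $\mathbb C_p$, exhaust $\mathcal S$ by closed polydiscs $\mathcal S_j$. Tate algebras are factorial, so the reduced hypersurface $Z$ has an equation $P_j$ on $\mathcal S_j\times\{|Y|\le p^j\}$. We may normalize it by $P_j|_{Y=0}=1$. On that region $P_{j+1}/P_j$ is a unit, so it has the form $1+\sum_{k\ge1}b_kY^k$ with $|b_k|<p^{-jk}$. Hence the $P_j$ converge to an entire equation $P$ for $Z$, with constant term $1$.

Such an equation is unique, since an entire unit in $Y$ is constant. So $P$ is defined over $E$. Finally, $P$ has no zeros in $|Y|<1$, so $|a_k|\le1$ everywhere. ∎

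Call $(r,\delta)\in X_{\rm tri}$ a **test point** if $\delta_i|_{\mathcal O_K^\times}=z^{1-i}\xi_i$, where $\xi_1,\dots,\xi_n$ are pairwise distinct characters of finite order. Here the exponent $1-i$ is the same at every embedding.

**Corollary 3.3.** *Every irreducible component $\mathcal C$ of $X_{\rm tri}$ contains test points with slope arbitrarily close to $\inf_{\mathcal C}\mathrm{sl}$.*

*Proof.* Take as coordinates $w_1,\dots,w_N$ on $\mathcal S$ the $y_j$ and the functions $(\delta_iz^{i-1})(g)-1$. Here $g$ runs through a $\mathbb Z_p$-basis of a complement to the torsion in $\mathcal O_K^\times$. Let $\Sigma$ be the set of points $(\zeta_1-1,\dots,\zeta_N-1)$, where the $\zeta_j$ are pairwise distinct $p$-power roots of unity. Every point of $\mathcal C$ above $\Sigma$ is a test point.

We claim that $\sup_\Sigma|a|=\sup_{\mathcal S}|a|$ for $a\in\mathcal O[[w]]$. After scaling, we may assume $a\not\equiv0\pmod\varpi$. Let $w^\alpha$ be the lexicographically least monomial of $a\bmod\varpi$. Choose a point of $\Sigma$ with
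$$\mathrm{val}(w_j)>\sum_{k>j}\alpha_k\mathrm{val}(w_k)\quad\text{for all }j,\qquad\mathrm{val}(w^\alpha)<\mathrm{val}(\varpi).$$
This monomial strictly dominates all others, so $\mathrm{val}(a(w))=\mathrm{val}(w^\alpha)$. That valuation can be made arbitrarily small, which proves the claim.

Suppose that all test points of $\mathcal C$ have slope at least $b$. Newton polygons give $|a_k|\le p^{-kb}$ on $\Sigma$, and hence on $\mathcal S$. Then $P$ has no zeros in $|Y|<p^b$, so all points of $\mathcal C$ have slope at least $b$. ∎

Theorem 3.2 and Corollary 3.3 hold with the same proofs for a finite product of trianguline varieties. One takes $U$ to be the product of the functions $U$ of the factors.

## 4. Two local lemmas

We use Berger's correspondence [Ber] between triangulations and flags in filtered $(\varphi,N)$-modules. We also use the standard fact that a triangulated module is de Rham if its parameter is locally algebraic with strictly decreasing weights. This follows from $H^1(G_K,t^kB^+_{\rm dR})=0$ for $k\ge1$.

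**Lemma 4.1.** *Let $x=(r,\delta)$ be a test point, and let $\mathbf h$ be the weight of $\delta$. Then $X_{\rm tri}$ is normal at $x$, and at least one of the following holds.*

*(a) For some $w\in S_n^{\mathrm{Hom}(K,E)}$, the point $(r,\delta z^{w\mathbf h-\mathbf h})$ lies in $X_{\rm tri}$ and has slope at most $\mathrm{sl}(x)-\mathrm{val}(\pi)$.*

*(b) The representation $r$ is potentially crystalline of weight zero. Let $r'$ lie on the component of the potentially crystalline lifting space through $r$. Write $\mathrm{WD}(r')=\bigoplus\beta_i$ with $\beta_i|_{\mathcal O_K^\times}=\xi_i$. Then $(r',(z^{1-i}\beta_i)_i)$ is a test point on the component of $X_{\rm tri}$ through $x$.*

*Proof.* Since the $\xi_i$ are distinct, (T3) applies, and the parameter $\delta'$ in (T2) is regular. So $(r,\delta')\in X_{\rm tri}$. Comparing Sen weights gives $\delta'=\delta z^{w\mathbf h-\mathbf h}$ for some $w$.

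Suppose that $w\ne1$. Since $\mathbf h$ is strictly decreasing, every initial partial sum of $w\mathbf h-\mathbf h$ is nonpositive at each embedding, and at least one is negative. This gives (a).

Suppose that $w=1$. Then $r$ is de Rham. Its monodromy operator vanishes because the $\xi_i$ are distinct. On the component $Z$ of the potentially crystalline lifting space through $r$, inertia splits the Weil–Deligne representation into lines, so the $\beta_i$ vary analytically.

Consider the condition that the flag $(\bigoplus_{j\le i}\beta_j)_i$ be in general position with respect to the Hodge filtrations. It is Zariski open on $Z$, and it holds at $r$. Where it holds, $(r',(z^{1-i}\beta_i)_i)\in U^{\rm reg}$. By density, all of $Z$ maps into $X_{\rm tri}$. Since $Z$ is irreducible, it maps into the unique component through $x$. ∎

Now fix weights $h_{\tau,1}>\dots>h_{\tau,n}$ for each embedding $\tau$. For a parameter $\delta$ with these weights, let $\delta^{i,\tau}$ be its algebraic twist which interchanges $h_{\tau,i}$ and $h_{\tau,i+1}$.

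**Lemma 4.2.** *The semistable lifting space with these weights has a Zariski dense set of points $r$ for which there is a parameter $\delta_i=z^{h_i}\mathrm{unr}(\phi_i)$ satisfying*
$$(r,\delta)\in X_{\rm tri},\qquad(r,\delta^{i,\tau})\notin X_{\rm tri}\quad\text{for all }i<n\text{ and all }\tau.$$

*Proof.* Let $q_K$ be the cardinality of the residue field and $\Phi$ the linearized Frobenius, so that $N\Phi=q_K\Phi N$. The completed local rings of the lifting space are formally smooth over the moduli problem of filtered $(\varphi,N)$-modules [Kis1, Proposition 3.3.1]. For fixed $N$, the possible $\Phi$ form a coset of the centralizer of $N$, which is connected. We may therefore restrict to the dense set of $r$ such that:

- $\mathrm{WD}(r)=\bigoplus_j\mathrm{Sp}(n_j)\otimes\mathrm{unr}(\alpha_j)$, where the $\alpha_j$ avoid any prescribed finite set of nontrivial multiplicative relations;
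- the Hodge filtrations are in general position with respect to all $\Phi$-stable flags.

Order the eigenvalues $\phi_i$ block by block, starting each block with $\ker N$. This gives a triangulation $\mathrm{Fil}_\bullet$ of $D=D_{\rm rig}(r)$ with parameter $\delta$. By the choice of the $\alpha_j$, we may assume:

(i) The $\phi_i$ are distinct. The relation $\phi_j=q_K\phi_i$ holds only when $j=i+1$ and both indices belong to one block.

(ii) For each $i$, the product $\phi_1\cdots\phi_i$ is a simple eigenvalue of $\wedge^i\Phi$.

*The point $(r,\delta)$ lies in $X_{\rm tri}$.* We construct inductively a pointed affinoid $S_i$ with a triangulated family $\mathcal D_i$ specializing to $\mathrm{Fil}_iD$, such that the weight map $S_i\to\mathcal W^i$ is smooth. Start with a neighbourhood of $\delta_1$ in $\mathcal T$.

Over $S_i\times\mathcal T$, twist $\mathcal D_i$ by the inverse of the universal character. Its cohomology is computed by a perfect complex compatible with base change [KPX, §4.4]. At the base point, (i) gives $H^0=0$. It also gives $b:=\dim H^2\le1$, with equality only if $i$ and $i+1$ lie in one block.

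Locally the complex is therefore a map $\partial$ of free modules in degrees $1$ and $2$, of ranks $a$ and $b$. Let $S_{i+1}$ be a neighbourhood of the class of $\mathrm{Fil}_{i+1}D$ in
$$\{(s,c)\in(S_i\times\mathcal T)\times\mathbb A^a:\partial_s(c)=0\}.$$
The tautological class defines $\mathcal D_{i+1}$. If $b=0$, the required smoothness is clear.

If $b=1$, we claim that the equation has nonzero derivative in the direction of unramified twists of $\delta_{i+1}$. Otherwise $\mathrm{Fil}_{i+1}D/\mathrm{Fil}_{i-1}D$ has a deformation over the dual numbers with parameter $(\delta_i,\delta_{i+1}\mathrm{unr}(1+\epsilon))$. It is a de Rham extension of crystalline modules, so it is semistable. Its monodromy is nonzero modulo $\epsilon$. This forces $\phi_{i+1}(1+\epsilon)=q_K\phi_i$, which is absurd. So $S_{i+1}\to S_i\times\mathcal W$ is smooth near the base point, completing the induction.

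A family which is étale at a rigid point comes from a Galois representation on an affinoid neighbourhood of that point [KL, Theorem 0.2]. Choose a basis extending that of $r$, and shrink $S_n$ so that the reduction is constantly $\bar r$. We obtain a map $S_n\to\mathfrak X\times\mathcal T^n$. Points with non-integral weight differences accumulate at the base point, and they map into $U^{\rm reg}$. Hence $(r,\delta)\in X_{\rm tri}$.

*The other points do not lie in $X_{\rm tri}$.* By semicontinuity, every $(r,\delta')\in X_{\rm tri}$ satisfies
$$\mathrm{Hom}\big(\mathcal R(\delta'_1\cdots\delta'_i),\wedge^iD\big)\ne0.$$
The module $\wedge^iD$ is a successive extension of the $\mathcal R(\prod_{j\in J}\delta_j)$ with $|J|=i$. A nonzero map $\mathcal R(\alpha)\to\mathcal R(\beta)$ exists only if $\alpha/\beta=z^k$ with all $k_\tau\ge0$. For $\delta'=\delta^{i,\tau}$, the weight at $\tau$ excludes $J=\{1,\dots,i\}$, and (ii) excludes every other $J$. ∎

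## 5. Every component is automorphic

### 5.1. The patched eigenvariety

We use the setting of [BHS1, §3] and [BHS3, §5.1].

- $F/F^+$ is a CM extension, unramified at all finite places and split above $p$, with $\zeta_p\notin F$.
- $G/F^+$ is a unitary group in $n$ variables, split by $F$, compact at infinity and quasi-split at all finite places.
- $S$ is a finite set of split places containing the set $S_p$ of places above $p$.
- $U^p$ is a sufficiently small tame level, hyperspecial outside $S$.
- $\bar\rho(G_{F(\zeta_p)})$ is adequate, and the localization $\widehat S$ at $\bar\rho$ of the space of $p$-adic automorphic forms of tame level $U^p$ is nonzero.

For $v\in S\setminus S_p$, the lifts of $\bar\rho_v$ have bounded conductor. We shrink $U_v$ so that every generic representation attached to such a lift has $U_v$-fixed vectors. We use base change and descent between $G$ and $\mathrm{GL}_n/F$ [Lab], and local–global compatibility, without further comment.

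Let $R_v$ be the reduced $\mathcal O$-flat quotient of the lifting ring at $v$. Let $R^{\rm glob}$ be the conjugate self-dual deformation ring, unramified outside $S$, with local conditions $R_v$. Put $K_p=\prod_{v|p}\mathrm{GL}_n(\mathcal O_{F^+_v})$.

Patching [CEGGPS, §2; BHS1, §3.2] gives a ring
$$R_\infty=\big(\widehat\otimes_{v\in S}R_v\big)[[t_1,\dots,t_g]]$$
and a finite $R_\infty[[K_p]]$-module $M_\infty$. This module has an action of $G(F^+\otimes\mathbb Q_p)$ and is projective as a profinite $\mathcal O[[K_p]]$-module. Let $\Pi_\infty$ be its Banach dual. There is an ideal $\mathfrak a\subset R_\infty$ such that $M_\infty/\mathfrak a$ is finite over $\mathcal O[[K_p]]$ and $\Pi_\infty[\mathfrak a]=\widehat S$, compatibly with a surjection $R_\infty/\mathfrak a\to R^{\rm glob}$.

Now write $X_{\rm tri}$ for the product of the trianguline varieties at $S_p$. Let $\mathfrak X^p$ be the rigid generic fibre of $(\widehat\otimes_{v\in S\setminus S_p}R_v)[[t_1,\dots,t_g]]$. At each $v|p$, put
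$$\iota(\delta)=\delta_B\cdot(\delta_1,\delta_2\chi,\dots,\delta_n\chi^{n-1}),$$
where $\delta_B$ is the modulus character. The patched eigenvariety $X_p$ consists of the pairs $(y,\delta)$ such that $\iota(\delta)$ occurs in Emerton's Jacquet module of $\Pi_\infty[\mathfrak m_y]^{\rm an}$. We use three known results.

**(P1)** $X_p$ is a union of irreducible components of $\mathfrak X^p\times X_{\rm tri}$ [BHS1, Théorème 3.21].

**(P2)** Let $\delta$ be locally algebraic with strictly decreasing weights $\mathbf h$. If $(y,\delta z^{w\mathbf h-\mathbf h})\in X_p$ for some $w$, then $(y,\delta)\in X_p$. This is a case of the strong linkage theorem [BHS2, Theorem 5.5].

**(P3)** Suppose that $\bar\rho$ has an automorphic lift which is potentially diagonalizable above $p$. Choose a component of $R_v[1/p]$ for each $v\in S\setminus S_p$. For each $v|p$, choose a potentially diagonalizable component of a potentially crystalline lifting space of regular weight. Then $\bar\rho$ has a conjugate self-dual automorphic lift, unramified outside $S$, lying on all the chosen components [BLGG, Theorem A.4.1].

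**Theorem 5.1.** *Assume (PD$_n$). Then $X_p=\mathfrak X^p\times X_{\rm tri}$.*

*Proof.* We first check the hypothesis of (P3). Since $\widehat S\ne0$, there are nonzero mod $p$ forms localized at $\bar\rho$ and fixed by the pro-$p$ Iwahori subgroup. An affine generic character of that subgroup is trivial modulo $\varpi$. Since $U^p$ is sufficiently small, these forms lift to forms of weight zero transforming by this character.

An irreducible representation containing an affine generic character is supercuspidal [GR, §9]. So $\bar\rho$ has an automorphic lift which is potentially crystalline of weight zero. By (PD$_n$), it is potentially diagonalizable.

Fix a component $\mathfrak Y$ of $\mathfrak X^p$. By our choice of $E$, it is geometrically irreducible. Call a component $\mathcal C$ of $X_{\rm tri}$ *good* if $\mathfrak Y\times\mathcal C\subset X_p$, and *bad* otherwise. By (P1) and the normality in Lemma 4.1, we have the following criterion.

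> A component $\mathcal C$ is good if $X_p$ contains a point $(y^p,x)$, where $x\in\mathcal C$ is a test point and $\mathfrak Y$ is the only component of $\mathfrak X^p$ through $y^p$.

Suppose that bad components exist. Let $s_0\ge0$ be the infimum of the slope on their union, and put $c=\min_{v|p}\mathrm{val}(\pi_v)>0$. By Corollary 3.3, some bad component $\mathcal C$ contains a test point $x=(r,\delta)$ with
$$\mathrm{sl}(x)<s_0+c.$$

Suppose that Lemma 4.1(a) holds at some place. It gives a point $x'=(r,\delta z^{w\mathbf h-\mathbf h})\in X_{\rm tri}$ of slope less than $s_0$. Every component through $x'$ is good, so $\mathfrak Y\times\{x'\}\subset X_p$. By (P2), $\mathfrak Y\times\{x\}\subset X_p$. The criterion shows that $\mathcal C$ is good.

Otherwise Lemma 4.1(b) holds at every place. By (PD$_n$) and (P3), there is an automorphic lift $\rho'$ lying on $\mathfrak Y$ away from $p$, and on the potentially crystalline components through $r$ above $p$. Let $x'=(\rho'_p,\delta')\in\mathcal C$ be the test point given by Lemma 4.1(b).

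Above $p$, the automorphic representation is the irreducible principal series attached to the characters $\beta_i$. Its Jacquet module contains every ordering of them, and in particular contains $\iota(\delta')$. So $(\rho',\delta')\in X_p$. Away from $p$ the local components are generic, so $\rho'$ gives a smooth point of $\mathfrak X^p$ [BLGGT, Lemma 1.3.2]. The criterion again shows that $\mathcal C$ is good.

Both cases contradict the choice of $\mathcal C$. ∎

In particular, for any characteristic zero point $\rho$ of $R^{\rm glob}$, every choice of regular triangulations above $p$ is realized by a finite slope eigenform. This is a $p$-adic companion forms theorem.

### 5.2. Semistable lifts

Fix regular Hodge–Tate weights above $p$. Let $R^{\rm st}_\infty$ and $R^{\rm st}$ be the quotients of $R_\infty$ and $R^{\rm glob}$ obtained by imposing semistability with these weights.

**Theorem 5.2.** *Assume (PD$_n$). Then $R^{\rm st}$ is finite over $\mathcal O$, and all its $\overline{\mathbb Q}_p$-points are automorphic.*

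*Proof.* Let $V_\lambda$ be the algebraic representation corresponding to the chosen weights. Let $\mathrm{Iw}\subset K_p$ be the Iwahori subgroup, and choose a stable lattice $V_\lambda^\circ$. Put
$$M=M_\infty\otimes_{\mathcal O[[\mathrm{Iw}]]}V_\lambda^\circ.$$
This is a finite $R_\infty$-module. Its fibre at a closed point $y$ of $\operatorname{Spec}R_\infty[1/p]$ is dual to $\mathrm{Hom}_{\rm Iw}(V_\lambda,\Pi_\infty[\mathfrak m_y])$.

Suppose that the components of $y$ above $p$ are as in Lemma 4.2. By Theorem 5.1, $(y,\delta)\in X_p$. So $\Pi_\infty[\mathfrak m_y]^{\rm an}$ contains a nonzero Hecke eigenvector $f$ of character $\iota(\delta)$, fixed by a compact open subgroup of the unipotent radical of $B$.

Let $\alpha=(i,\tau)$ be a simple root. If $X_{-\alpha}^{\langle\lambda,\alpha^\vee\rangle+1}f$ is nonzero, it is an eigenvector of the same kind with character $\iota(\delta^{i,\tau})$ [Eme, Proposition 4.4.4]. This is impossible by (P1) and Lemma 4.2. So all these vectors vanish, and $f$ generates $V_\lambda$ under the Lie algebra.

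Thus $f$ lies in a locally algebraic subrepresentation $V_\lambda\otimes\pi$. The smooth representation $\pi$ has an unramified character in its Jacquet module, so $\pi^{\rm Iw}\ne0$. Hence $y\in\operatorname{Supp}M$.

These points are Zariski dense in the $\mathcal O$-flat scheme $\operatorname{Spec}R^{\rm st}_\infty$. So $\operatorname{Supp}M$ contains that scheme. It follows that $M\otimes_{R_\infty}R^{\rm st}$ has full support over $R^{\rm st}$. It is a quotient of $M/\mathfrak a$, which is finite over $\mathcal O$. Hence $R^{\rm st}$ is finite over $\mathcal O$.

At each characteristic zero point $y$ of $R^{\rm st}$ we have $\mathrm{Hom}_{\rm Iw}(V_\lambda,\widehat S[\mathfrak m_y])\ne0$. This space consists of classical automorphic forms. ∎

## 6. Proofs of the main theorems

**Proof of Theorem C.** Choose a solvable CM extension $F'/F$, linearly disjoint from $\overline F^{\ker\bar\rho}(\zeta_p)$, such that:

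- $F'/F'^+$ is unramified at finite places and split above $p$, and $4\mid[F'^+:\mathbb Q]$;
- $\rho$ and the given automorphic lift of $\bar\rho$ ramify only at split places;
- $\rho|_{G_{F'}}$ is semistable above $p$.

The given automorphic lift descends to a definite unitary group over $F'^+$, so we are in the setting of §5. Theorem 5.2 shows that $\rho|_{G_{F'}}$ is automorphic. Solvable descent [BLGGT, Lemma 2.2.2] finishes the proof. ∎

**Proof of Theorem A.** Let $\rho_0$ be a modular lift of $\bar\rho$ of regular weight. Choose a quadratic CM extension $F'/F$, split above $p$ and at the ramified places of $\rho$ and $\rho_0$, and linearly disjoint from $\overline F^{\ker\bar\rho}(\zeta_p)$.

There are congruent algebraic characters $\theta,\theta_0$ of $G_{F'}$ such that $\rho|_{G_{F'}}\otimes\theta$ and $\rho_0|_{G_{F'}}\otimes\theta_0$ satisfy the self-duality condition of Theorem C [BLGGT, Lemma A.2.5; CHT, Lemma 4.1.6]. Since (PD$_2$) holds, Theorem C applies. Untwist, and descend to $F$ by [BLGGT, Lemma 2.2.2]. ∎

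**Proof of Theorem B.** We follow the passage from automorphy lifting to multiplicities in [Kis3, GK, EG1]. The argument uses only (PD$_n$) and $p\nmid2n$.

By [EG2, Theorem 6.4.4], $\bar r$ has a potentially diagonalizable lift of regular weight. So [EG1, Corollary A.7] provides $F$ and $\bar\rho$ as in §5, with $F_v^+\cong K$ and $\bar\rho_v\cong\bar r$ for every $v|p$. As in [EG1, §5], we take $S=S_p\cup\{v_1\}$, where $R_{v_1}$ is formally smooth and all lifts at $v_1$ are unramified.

Choose $(*_v,\lambda_v,\tau_v)$ for each $v|p$. Let $\sigma^\circ$ be a lattice in $\sigma=\bigotimes_v\sigma^{*_v}(\lambda_v,\tau_v)$. Let $R_\infty(\sigma)$ and $R^{\rm glob}(\sigma)$ be the corresponding quotients. The first is a power series ring over $\widehat\otimes_{v|p}R^{*_v,\lambda_v,\tau_v}$.

The functor $M_\infty(-)=M_\infty\otimes_{\mathcal O[[K_p]]}-$ is exact. By the patching construction and local–global compatibility, $M_\infty(\sigma^\circ)$ is zero or maximal Cohen–Macaulay over $R_\infty(\sigma)$. See [CEGGPS, Lemma 4.18], whose argument applies to both kinds of types.

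Choose a solvable base change as in the proof of Theorem C which trivializes all the $\tau_v$. Restriction makes $R^{\rm glob}(\sigma)$ finite over the ring $R^{\rm st}$ of the larger field [BLGGT, Lemma 1.2.3]. By Theorem 5.2, $R^{\rm glob}(\sigma)$ is finite over $\mathcal O$.

For any choice of local components, the corresponding global deformation ring has dimension at least one [BLGGT, Proposition 1.5.1]. So every component of $R_\infty(\sigma)$ contains a characteristic zero point $y$ of $R^{\rm glob}(\sigma)$. By Theorem C, $y$ is automorphic.

The local components of this automorphic representation are generic, so $R_\infty(\sigma)$ is regular at $y$ [All, Theorem D]. Hence $M_\infty(\sigma^\circ)$ is locally free at $y$. By multiplicity one for $G$ [Lab] and for the types [EG2, Theorem 8.2.1], its rank is the dimension $m$ of the $U_{v_1}$-invariants of an unramified principal series. This number is positive and independent of $y$ and $\sigma$.

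Thus $M_\infty(\sigma^\circ)$ has generic rank $m$ on every component. By [Kis3, §1.3],
$$e\big(M_\infty(\sigma^\circ/\varpi)\big)=m\prod_{v|p}e(R^{*_v,\lambda_v,\tau_v}/\varpi).\tag{6.1}$$
If one of the local rings is zero, both sides vanish. Multiplicities of patched modules are taken in the common dimension of the nonzero rings $R_\infty(\sigma)/\varpi$.

Fix $v_0|p$. At the other places above $p$, fix data with nonzero lifting rings, and let $\sigma'$ be the tensor product of the corresponding lattices. For a Serre weight $\sigma_0$ at $v_0$, put
$$\mu_{\sigma_0}(\bar r)=\frac{e\big(M_\infty(\sigma_0\otimes\sigma')\big)}{m\prod_{v\ne v_0}e(R^{*_v,\lambda_v,\tau_v}/\varpi)}\ge0.$$
Exactness and (6.1) give the asserted formula. The reductions of the algebraic representations span the Grothendieck group of mod $p$ representations of $\mathrm{GL}_n(\mathcal O_K)$ over $\mathbb Z$ [EG1, §4.1]. So the $\mu_{\sigma_0}(\bar r)$ are integers, and they are unique. ∎
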